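\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{construction}[theorem]{Theorem-Construction}
\newtheorem{criterion}[theorem]{Criterion}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\elet}{\ell^{\mathrm{et}}}
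\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\vol}{vol}

\title[Lifting and semicontinuity]{Lifting of maps to varieties of general
type\\ and semicontinuity of the core}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D15, 32G05; Secondary 14E30, 32J27}

\begin{document}

\begin{abstract}
Let $X_0$ be a fibre of a smooth projective family over a curve. We show that
any dominant rational map from $X_0$ to a variety of general type factors
through a map which extends to the nearby fibres and has there a target of
general type. Thus, in smooth projective families, dominating a variety of
general type of dimension at least $p$ is a Zariski open condition, and limits
of weakly special varieties are weakly special. We also show, for K\"ahler
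families, that the dimension of Campana's core is Zariski upper
semicontinuous, so that small deformations of special manifolds are special.
No conjecture of the minimal model program is assumed.
\end{abstract}

\maketitle

A basic question about a fibre space $f\colon X\to Y$ is whether it survives
when $X$ is deformed, that is, to find the image of
\[
\Def(f)\to\Def(X).
\]
It always survives when $R^1f_*\cO_X=0$, by Horikawa \cite{H}. Further criteria
are due to Ran \cite{R1,R2} and Koll\'ar \cite{K3}, and the case of a
Calabi--Yau source, begun in \cite{R1}, is taken up again in \cite{B+}. For
targets of general type the two extreme cases are classical. Maps onto curves
of genus at least $2$ are detected by the topology of $X$ (Siu, Beauville,
Catanese; see \cite{Ca}), and being of general type is invariant in smooth
projective families (Siu \cite{Si}). In between, the maps that occur are only
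rational, and the blowups which resolve them need not deform with $X$, so the
theory of $\Def(f)$ does not apply.

For a projective manifold $X$, let $\ell(X)$ be the largest dimension of a
variety of general type rationally dominated by $X$. This is the \emph{Lang
dimension} of Abramovich \cite{A}. Let $\elet(X)$ be the maximum of $\ell$ over
the connected finite \'etale covers of $X$, and let $\ess(X)$ be the dimension
of the base of the \emph{core}, Campana's maximal fibre space from $X$ onto an
orbifold of general type \cite{C}. One has $\ell\le\elet\le\ess$. The manifold
is \emph{weakly special} if $\elet(X)=0$ \cite{CSS} and \emph{special} if
$\ess(X)=0$; the two notions differ \cite{BT,BCJW}. Campana conjectured that
$\ess$ is deformation invariant, and asked whether it is at least upper or
lower semicontinuous \cite[\S6]{C}; see also \cite[\S10]{ADGWX}. The
unconditional results on families in \cite{A,C} concern very general fibres.

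In this paper we prove that in a smooth projective family $\ell$ and $\elet$
are Zariski lower semicontinuous, while $\ess$ is Zariski upper semicontinuous
(Theorems \ref{lang} and \ref{core}). So if the base is irreducible, $X_0$ is
any fibre and $X_s$ is a general one, then
\[
\elet(X_0)\le\elet(X_s)\le\ess(X_s)\le\ess(X_0).
\]
In particular, if one fibre is special, then the general fibre is special and
every fibre is weakly special. The statement on $\ess$ answers Campana's
question and holds for K\"ahler families too. The statement on $\ell$ lies
deeper and follows from our main result, Theorem \ref{main}.

The plan of reaching a quotient of general type through a sequence of smaller
fibre spaces goes back to \cite{A,C}, where it rests on conjectures of
classification theory. We avoid these by using a lifting criterion for fibre
spaces (Criterion \ref{crit}) and a comparison of volumes.

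\section{Generalities}

Varieties are irreducible and defined over $\C$. Kodaira dimension,
plurigenera and Albanese varieties are those of a smooth projective model, and
a point counts as being of general type. A \emph{fibre space} is a dominant
rational map with irreducible general fibre. It is \emph{almost holomorphic}
if it restricts to a proper morphism between dense open sets. Recall that the
restriction of a divisorial valuation to a subfield $F\supset\C$, if
nontrivial, is divisorial. Its residue field then has transcendence degree one
less than $F$.

Let $T$ be a smooth affine curve, $0\in T$ a point, and $t$ a function with
divisor $0$ and with $dt$ nowhere zero. We freely replace $T$ by \'etale
neighbourhoods of $0$. The subscript $\eta$ denotes the geometric generic
fibre. By a \emph{klt family} we mean a klt variety $\cZ$, projective over
$T$, whose scheme-theoretic fibre $Z_0$ is a klt variety. In particular $Z_0$
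is irreducible and has rational singularities.

Let $\cZ$ be a klt family and $Z_{(j)}$ the subscheme $t^{j+1}=0$. Let
$g\colon Z^\circ\to W$ be a proper morphism from an open subset of $Z_0$ to a
smooth variety, with $g_*\cO_{Z^\circ}=\cO_W$, and put
$\cA_j=g_*(\cO_{Z_{(j)}}|_{Z^\circ})$.

\begin{definition}
The map $g$ has the \emph{lifting property} if $\cA_j\to\cO_W$ is surjective
for every $j$.
\end{definition}

Suppose that $\cA_{j-1}\to\cO_W$ is surjective. By induction all restrictions
$\cA_{j-1}\to\cA_i$ are surjective, so $W_{(j-1)}=(W,\cA_{j-1})$ is a flat
deformation of $W$ over $\C[t]/(t^j)$. The coboundary
$\cA_{j-1}\to R^1g_*\cO_{Z^\circ}$ of
\[
0\to\cO_{Z_0}\xrightarrow{\,t^j\,}\cO_{Z_{(j)}}\to\cO_{Z_{(j-1)}}\to0
\]
is a $\C[t]$-linear derivation into a sheaf killed by $t$. It therefore
defines an element
\begin{equation}\label{obs}
o_j\in\Hom(\Omega_W,R^1g_*\cO_{Z^\circ}),
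\end{equation}
and a function $z$ on $W$ lifts locally to $\cA_j$ if and only if
$o_j(dz)=0$. This is the obstruction used in \cite{R1,K3}.

\begin{lemma}\label{hilb}
Suppose that $g$ is flat, has the lifting property, and that
$h^0(\cO_\Phi)=1$ for all its fibres $\Phi$. Then there is an open subvariety
$\cH\subset\Hilb(\cZ/T)$, smooth over $T$, whose subschemes $t^{j+1}=0$ are
the $W_{(j)}$. Its universal family $h\colon\cU\to\cH$ has irreducible general
fibre, and the projection $u\colon\cU\to\cZ$ is \'etale. After \'etale base
change, $H_\eta$ is irreducible.
\end{lemma}

\begin{proof}
The maps $Z_{(j)}|_{Z^\circ}\to W_{(j)}$ are flat by the fibrewise criterion,
so they define compatible maps $W_{(j)}\to\Hilb(\cZ/T)$. These are injective
on points. For $\Phi=g^{-1}(w)$, the tangent space of $\Hilb(Z_0)$ at $[\Phi]$
is $H^0(\cO_\Phi)\otimes T_wW=T_wW$. Hence the completed local ring of
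$\Hilb(\cZ/T)$ at $[\Phi]$ has embedding dimension at most $1+\dim W$, and it
surjects onto a power series ring in $t$ and $\dim W$ further variables. The
surjection is thus an isomorphism, which gives $\cH$. The map $u$ is an open
immersion modulo each $t^{j+1}$, so it is \'etale along the central fibre. As
$h$ is proper, we may shrink $\cH$ around $W$ so that $u$ is \'etale and the
fibres of $h$ are connected. Then $\cU$ is normal, so the general fibre is
irreducible. Finally $\cH\to T$ has a section after \'etale base change, and we
keep the component containing $W$.
\end{proof}

The map $u$ may have degree greater than $1$, so we have not obtained a fibre
space on $\cZ$. This difficulty is dealt with in Proposition \ref{step}. Our
criterion for lifting is the following.

\begin{criterion}\label{crit}
Let $\cZ$ be a klt family, and let $a\colon Z_0\rat W$ and $e\colon W\rat B$
be fibre spaces such that

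{\rm(i)} $b=e\circ a$ is almost holomorphic;

{\rm(ii)} on a general fibre $\Psi$ of $b$, the map $a$ is birationally the
Albanese map $\Psi\to\Alb\Psi$, which is surjective with connected fibres;

{\rm(iii)} $\kappa(W)=\dim B$.

\noindent Then $b$ has the lifting property over a dense open subset of $B$.
\end{criterion}

\begin{proof}
Since $\Psi$ is klt, its Albanese map is a morphism. So over a small smooth
affine open set $B^\circ\subset B$ we have proper morphisms
\[
Z^\circ\xrightarrow{\,a\,}W^\circ\xrightarrow{\,e\,}B^\circ,
\]
where $Z^\circ$ is open in $Z_0$ and $W^\circ$ is a torsor under an abelian
scheme. We may assume that the $R^ib_*\cO$ are locally free and commute with
base change, and that $\Omega_{W^\circ}$ is an extension of trivial bundles.
The map $H^i(\Alb\Psi,\cO)\to H^i(\Psi,\cO)$ is injective for all $i$ and
bijective for $i=1$. The same then holds for
$H^i(W^\circ,\cO)\to H^i(Z^\circ,\cO)$, and the Leray sequence gives
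$H^0(W^\circ,R^1a_*\cO)=0$. Thus the group \eqref{obs} vanishes for $a$, and
$a$ has the lifting property.

Next, $a$ is flat with $h^0(\cO_\Phi)=1$ over an open set
$W^*\subset W^\circ$ whose complement has codimension at least $2$. Indeed, at
a point of codimension $1$ the higher direct images of the canonical sheaf of
a resolution of $Z^\circ$ are torsion free \cite{K1}, hence free. By duality
and rationality of the singularities, the $R^ia_*\cO$ are free there too, so
they commute with base change.

Apply Lemma \ref{hilb} over $W^*$, and let $\bar\cH\supset\cH$ be smooth and
projective over $T$. Its central fibre has a component birational to $W$. By a
theorem of Takayama \cite{T}, the plurigenera of a component of a special
fibre are at most those of the general fibre. Hence
$\kappa(\bar H_\eta)\ge r$, where $r=\dim B$. The ratios of pluricanonical
forms on the generic fibre therefore form a field of transcendence degree at
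least $r$ over $\C(T)$, and its residue field along $W$ has transcendence
degree at least $r$. So for some $m$ there are $m$-canonical forms
$s_0,\dots,s_r$ on the generic fibre whose ratios $s_i/s_0$ restrict to
algebraically independent functions $z_1,\dots,z_r$ on $W$.

After multiplying by a rational function on $T$, we may assume that the $s_i$
are regular on $\cH$ and that $s_0|_{W^*}\ne0$. They give relative
$m$-canonical forms on each $W^*_{(j)}$. These extend to $W^\circ_{(j)}$,
which is Cohen--Macaulay. As $K_{W^\circ}$ is trivial, $s_0$ is nowhere zero
once $B^\circ$ is shrunk. Then the $z_i$ are functions on $B^\circ$ which lift
to every $W^\circ_{(j)}$, hence to every $Z_{(j)}|_{Z^\circ}$. Each
obstruction \eqref{obs} for $b$ thus kills $dz_1,\dots,dz_r$. Its target is
locally free, so it is zero.
\end{proof}

\begin{remark}
Elliptic K3 surfaces show that (iii) cannot be dropped.
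\end{remark}

We next show that every fibre space over a variety of general type can be
refined to one satisfying the criterion. We use the theorem of Hacon and
McKernan \cite{HM} that a proper birational morphism onto a klt variety has
rationally chain connected fibres. In particular, under a rational map from a
klt variety to a projective one, the total transform of each point is
rationally chain connected.

\begin{definition}
A fibre space $Z\rat B$ is \emph{rationally closed} if, on every projective
klt variety birational to $Z$, it is almost holomorphic and its very general
fibre contains every rational curve that it meets.
\end{definition}

\begin{lemma}\label{closed}
A fibre space onto a non-uniruled variety $Y$ is rationally closed.
\end{lemma}

\begin{proof}
Take $Y$ projective. The total transforms of the points of indeterminacy form
a closed subset of $Y$ covered by rational curves. Over its complement the map
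is a proper morphism. Both assertions follow, since no rational curve passes
through a very general point of $Y$.
\end{proof}

\begin{lemma}\label{iitaka}
Let $W'\rat W$ be a fibre space whose general fibre has maximal Albanese
dimension, with $\kappa(W)\ge0$. Then $\kappa(W')\ge0$, and the map from $W'$
to the base of the Iitaka fibration of $W$ factors through the Iitaka
fibration of $W'$.
\end{lemma}

\begin{proof}
Take smooth projective models. For fibres of maximal Albanese dimension, which
have $\kappa\ge0$, subadditivity of the Kodaira dimension holds \cite{F}. So
$\kappa(W')\ge0$. Let $J$ be a very general fibre of the Iitaka fibration of
$W'$, and let $J\rat J'\to W$ be a smooth model of the Stein factorization of
its map to $W$. The general fibre of $J\rat J'$ again has maximal Albanese
dimension, so $\kappa(J')\le\kappa(J)=0$. As the $J'$ cover $W$, the divisor
$K_{J'}-K_W|_{J'}$ is effective. Hence the pluricanonical maps of $W$ are
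constant on $J'$.
\end{proof}

\begin{construction}\label{refine}
Let $Z$ be a projective klt variety and $f\colon Z\rat Y$ a fibre space with
$Y$ of general type. Then $f$ is a composite of fibre spaces
\[
Z\overset{a}{\rat}W\overset{e}{\rat}B\rat Y,
\]
where $a$ and $e$ satisfy {\rm(i)--(iii)} of Criterion \ref{crit}, $e$ is the
Iitaka fibration of $W$, and $b=e\circ a$ is rationally closed.
\end{construction}

\begin{proof}
Let $b\colon Z\rat B$ be rationally closed, with general fibre $\Psi$. The
Stein factorizations $\Psi\to\Psi'\to\Alb\Psi$ of the Albanese morphisms fit
into fibre spaces $Z\rat W(b)\rat B$, which do not depend on the klt model.
Call $b$ \emph{admissible} if $f$ factors through $b$, if $\kappa(W(b))\ge0$,
and if $W(b)\rat B$ factors through the Iitaka fibration of $W(b)$. By Lemmas
\ref{closed} and \ref{iitaka}, $f$ itself is admissible. Choose $b$ admissible
with $\dim B$ maximal. Put $W=W(b)$, let $W\rat B'$ be its Iitaka fibration,
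and let $b'\colon Z\rat B'$ be the composite.

The restriction of $W\rat B'$ to $\Psi'$ is given by pluricanonical forms and
has fibres with $\kappa=0$, so it is the Iitaka fibration of $\Psi'$. We now
use Kawamata's structure theorem for normal varieties finite over an abelian
variety \cite[Theorem 13]{Ka}. It says that this fibration is a morphism
$\Psi'\to\Psi''$, that $\Psi''$ is finite over an abelian variety, and that
the general fibre is an abelian variety. Since $\Psi''$ contains no rational
curve, $b'$ is rationally closed. By the universal property of the Albanese
map, $Z\rat W$ factors through a fibre space $W(b')\rat W$, and the general
fibre of the latter has maximal Albanese dimension. So $b'$ is admissible by
Lemma \ref{iitaka}. By maximality $B'\rat B$ is birational. Then $\Psi''$ is a
point, so $\Psi'$ is an abelian variety and equals $\Alb\Psi$.
\end{proof}

Finally we need two inequalities. What matters in both is that the constant is
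independent of the divisor.

\begin{lemma}\label{vol}
Let $W\rat B$ be the Iitaka fibration of a variety $W$, put $r=\dim B$, and
fix $n$. There is $c>0$ with the following property. Let $(Z,\Delta)$ be a
projective klt pair of dimension $n$ such that the $\Q$-divisor $D=K_Z+\Delta$
is nef and big. Let $Z\rat W$ be a fibre space, and $\Psi$ a general fibre of
$Z\rat B$. Then $D^n\ge c\,D^{n-r}\cdot\Psi$.
\end{lemma}

\begin{proof}
Fix smooth projective models with $W\to B$ a morphism, and a very ample
divisor $L$ on $B$. We omit pullbacks from the notation. Fix a rational
$\delta>0$ such that $K_W-2\delta L$ is $\Q$-effective. Take a log resolution
$Z'$ of $(Z,\Delta)$ mapping to $W$, and a klt boundary $\Delta'$ such that
$D'=K_{Z'}+\Delta'$ is the sum of $D$ and an effective exceptional divisor.
As $D'$ is big on the general fibre over $W$, the divisor $K_{Z'/W}+\Delta'$
is pseudoeffective (Berndtsson--P\u aun; see \cite{PT}). Hence $D'-2\delta L$
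is pseudoeffective and $D'-\delta L$ is big.

By \cite[Variant 1.6]{PS}, the direct image on $B$ of $m(D'+(r+1)L)$ is
globally generated for all divisible $m$. It thus contains a trivial subsheaf
of full rank, and
\[
h^0\bigl(Z',m(D'+(r+2)L)\bigr)\ge h^0(\Psi,mD)\,h^0(B,mL).
\]
So $\vol(D'+(r+2)L)\ge D^{n-r}\cdot\Psi$. Adding the big divisor
$\frac{r+2}{\delta}(D'-\delta L)$ gives
$(1+\frac{r+2}{\delta})^n\vol(D')\ge D^{n-r}\cdot\Psi$, and $\vol(D')=D^n$.
\end{proof}

\begin{lemma}\label{dom}
Let $h\colon U\to H$ be a surjective morphism of smooth projective varieties
of dimensions $n$ and $r\ge1$, with general fibre $\Psi$. Let $L$ be the
pullback of a very ample divisor on $H$, let $M$ be ample on $U$, and let
$c>0$. There is $\delta>0$ with the following property. If $P$ is a nef and
big $\Q$-divisor on a smooth projective modification of $U$, such that $M-P$
is pseudoeffective and $P^n\ge c\,P^{n-r}\cdot\Psi$, then $P-\delta L$ is big.
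\end{lemma}

\begin{proof}
We use Siu's criterion \cite[Theorem 2.2.15]{L}: if $P$ and $Q$ are nef on a
$k$-fold and $P^k>kP^{k-1}Q$, then $P-Q$ is big. Put $d_i=P^{n-i}L^i$. Let
$i<r$, and suppose that $d_i>n\lambda d_{i+1}$ for a rational $\lambda>0$.
Then $P-\lambda L$ is big on the intersection of $i$ general members of $|L|$,
which is irreducible. Intersecting with $M^{n-i-1}$ we get
\[
\lambda\,L^{i+1}M^{n-i-1}\le PL^iM^{n-i-1}\le L^iM^{n-i}.
\]
As $L^{i+1}M^{n-i-1}>0$, this bounds $\lambda$. So $d_i\le Cd_{i+1}$ for
$i<r$, with $C$ independent of $P$. Now $L^r$ is numerically a fixed multiple
of $\Psi$, so the hypothesis gives $d_1\le C^{r-1}d_r\le C'd_0$, with $C'$
independent of $P$. By Siu's criterion any $\delta<1/(nC')$ will do.
\end{proof}

\section{Quotients}

A \emph{quotient} of a klt family $\cZ$ is a field $F$, with
$\C(T)\subset F\subset\C(\cZ)$, which is algebraically closed in $\C(\cZ)$. We
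say that $F$ is uniruled, or of general type, if the geometric generic fibre
of a model of $F$ over $T$ is, and we write $\dim F$ for the dimension of that
fibre. The order of vanishing along $Z_0$ restricts to a divisorial valuation
$v$ of $F$, with $v(t)=1$. We denote its residue field by
$F_0\subset\C(Z_0)$.

In this section $\cX\to T$ is smooth and projective with connected fibres.
Smoothness is used only in the next result. The estimate in its proof is in
the spirit of the weight functions of \cite{MN}.

\begin{proposition}\label{model}
Let $F$ be a non-uniruled quotient of $\cX$, with $n=\dim F\ge1$. There are a
smooth variety $\cV$, projective over $T$ with function field $F$, and an
ample divisor $A$ on $\cV$, with the following property. For each small
rational $\eps>0$ there are a klt family $\cZ^\eps$ with function field $F$,
and a $\Q$-Cartier divisor $D_\eps$ on it, nef and big over $T$, such that

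{\rm(i)} $v$ is the order of vanishing along $Z^\eps_0$;

{\rm(ii)} $D_\eps$ restricts on $Z_0^\eps$ to the log canonical divisor of a
klt pair;

{\rm(iii)} $K_{V_\eta}+\eps A-D_\eps$ is $\Q$-effective on a common resolution
of $V_\eta$ and $Z^\eps_\eta$.
\end{proposition}

\begin{proof}
Choose $\cV$ smooth over $T\setminus0$, such that its reduced central fibre
$S=\sum_{j\ge0}S_j$ has simple normal crossings and $v$ is the order along
$S_0$. Then $S_0$ has multiplicity $1$ in the fibre. Let $A$ be a general very
ample divisor. We claim that for small $\eps$ each $S_j$ with $j\ne0$ lies in
the stable base locus of $K_\cV+S+\eps A$.

Wedging with $dt/t$ identifies $\cO(K_\cV+S)$ with the sheaf of relative
logarithmic $n$-forms. At the generic point of $S_j$ it is generated by
$dz=dz_1\wedge\dots\wedge dz_n$, where the $z_i\in F$ restrict to a
transcendence basis on $S_j$. Let $\cL\subset\Omega^n_{\cX/T}$ be the
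saturated subsheaf generically spanned by $dz$. It is a line bundle, since
$\cX$ is smooth. Let $\cX'\to\cX$ be a resolution of $\cX\rat\cV$, and let
$E\subset\cX'$ be a prime divisor dominating $S_j$. Write $w$ for its
valuation and $C\subset X_0$ for its image. Let $\theta$ generate $\cL$ at the
generic point of $C$, and write $\theta=\rho\,dz$ with $\rho\in\C(\cX)$. At
the generic point of $E$, the module $\Omega^n_{\cX'/T}$ modulo torsion is
free, and its restriction to $E$ is $\Omega^n_E$. The restriction of $dz$ is
nonzero. Hence $w(\rho)\ge0$, with equality only if $\theta$ restricts to a
nonzero form on $C$.

Suppose equality holds. Near a general point of $C$, the form
$\theta\wedge dt$ is nowhere zero, decomposable and integrable. It defines a
regular foliation, given on a small analytic neighbourhood by a submersion
$\psi$ to $\C^n\times T$ over $T$, with connected fibres. The restriction of
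$\psi$ to $C$ is a submersion to $\C^n\times0$. Any nonzero $g\in F$ is
constant on the leaves, so it is the pullback by $\psi$ of a meromorphic
function. Hence $g/t^{v(g)}$ is a unit at the general point of $C$, and
$w(g)=v(g)w(t)$. This forces $S_j=S_0$. So $w(\rho)>0$ when $j\ne0$.

Let $A'$ be the pushforward to $\cX$ of the pullback of $A$ to $\cX'$. A
section $s$ of $m(K_\cV+S)+kA$ pulls back to a section of $\cL^m(kA')$. Indeed
this can be checked in codimension $1$ on $\cX$, and both over $T\setminus0$
and at the generic point of $S_0$, relative logarithmic forms are ordinary
relative forms. Thus $s=\phi\,\theta^m=\phi\rho^m\,dz^m$ with
$w(\phi)\ge-k\,w(A')$. So $s$ vanishes along $S_j$ as soon as
$m\,w(\rho)>k\,w(A')$. This proves the claim.

Since $V_\eta$ is not uniruled, $K_{V_\eta}$ is pseudoeffective \cite{BDPP},
so $K_\cV+S+\eps A$ is big over $T$. The pair $(\cV,S+\eps A)$ is dlt, and it
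becomes klt on subtracting a small multiple of the divisor of $t$. By
\cite{BCHM}, its minimal model program over $T$, with scaling, ends with a
$\Q$-factorial dlt pair whose log canonical divisor $D_\eps$ is semiample over
$T$. Let $\cZ^\eps$ be the underlying variety. Every divisor in the stable
base locus has been contracted, so $Z^\eps_0$ is the transform of $S_0$, with
multiplicity $1$. The pair is therefore plt. By adjunction $Z^\eps_0$ is klt
and (ii) holds, while (iii) holds for any minimal model.
\end{proof}

A quotient $F$ of a klt family $\cZ$ determines a rational map
$\chi\colon\cZ\rat\Chow(\cZ/T)$, which sends a general point to the closure of
the fibre through it. Since $\cZ$ is normal, $\chi$ is defined at a general
point $z\in Z_0$, and $\chi(z)$ is a connected cycle containing $z$. Given an
almost holomorphic fibre space $f\colon Z_0\rat Y$, we call $F$
\emph{vertical} if $\chi(z)$ lies in a fibre of $f$ for general $z\in Z_0$.

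\begin{lemma}\label{mrc}
Suppose that $Y$ is not uniruled and that $F$ is vertical. Then there is a
non-uniruled quotient $R\subset F$ with $\C(Y)\subset R_0$.
\end{lemma}

\begin{proof}
Let $R$ be given by the maximal rationally connected fibration of the generic
fibre \cite[IV.5]{K2}. It is not uniruled, by \cite{GHS}. Let $\cZ'$ be the
closure of the image of $\chi$. It is a model of $F$, and all the cycles it
parametrizes are connected. Its central fibre $Z_0'$ may be reducible.

Let $Y^\circ\subset Y$ be an affine open set over which $f$ is a proper
morphism $Z^\circ\to Y^\circ$, and let $y\in Y^\circ$ be very general. Consider
a rational curve in $Z'_0$, one of whose cycles lies in $f^{-1}(y)$. The nearby
cycles lie in $Z^\circ$, so each of them maps to a single point of $Y^\circ$.
As no rational curve passes through $y$, that point is $y$. So all the cycles
of the curve lie in $f^{-1}(y)$. The same follows for any rationally chain
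connected subset of $Z_0'$ containing one such cycle.

Take a smooth model $\cR$ of $R$ on which the centre of $v$ is a divisor. The
graph of $\cZ'\rat\cR$ is flat over the general points of this divisor. Its
fibres there are specializations of rationally connected varieties, so they
are rationally chain connected \cite[IV.3.5]{K2}. Now let $z,z'$ be points of
$Z_0$ at which all our maps are defined, with $z$ very general, and suppose
that they have the same image in $\cR$. Then $\chi(z)$ and $\chi(z')$ lie in a
rationally chain connected subset of $Z_0'$, so $f(z')=f(z)$. Hence
$\C(Y)\subset R_0$.
\end{proof}

The next step takes the place of the Iitaka fibration of $F$. The use of
divisors dominated by the canonical class for this purpose is suggested by
work of Campana and Peternell and of Schnell; see \cite{Sc}.

\begin{proposition}\label{step}
In Proposition \ref{model}, let $\cZ$ be one of the $\cZ^\eps$, and let
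$f\colon Z_0\rat Y$ be a fibre space with $Y$ of general type and
$\dim Y>0$. If $F$ is not of general type then, after \'etale base change,
$\cZ$ has a vertical quotient $F'\subsetneq F$.
\end{proposition}

\begin{proof}
Let $b\colon Z_0\rat W\rat B$ be given by Theorem-Construction \ref{refine},
and put $r=\dim B\ge1$. By Criterion \ref{crit} and Lemma \ref{hilb}, the
general fibres of $b$ belong to a family
\[
\cH\xleftarrow{\,h\,}\cU\xrightarrow{\,u\,}\cZ,
\]
with $u$ \'etale and $\cH$ smooth over $T$ of relative dimension $r$.

Fix a small $\eps$. Let $\Psi$ be a very general fibre of $b$, and
$\Psi^\eps$ the corresponding fibre on $Z_0^\eps$. The map $\cZ\rat\cZ^\eps$ is
an isomorphism at the generic points of $\Psi$ and $\Psi^\eps$. The total
transform of any point of $\Psi$ is rationally chain connected and meets
$\Psi^\eps$. It therefore lies in $\Psi^\eps$, because $b$ is rationally
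closed. So when a general fibre of $h$ specializes to $\Psi$, its birational
transform in $\cZ^\eps$ specializes to the cycle $\Psi^\eps$, with
multiplicity $1$ and with no other component.

Choose smooth projective models $h\colon U\to H$ of $U_\eta\to H_\eta$, such
that $U$ also maps to $V_\eta$. Let $P_\eps$ be the pullback of $D_\eps$ to a
modification of $U$, and let $\Psi_\eta$ be a general fibre of $h$.
Intersection numbers are constant in flat families, so
\[
P_\eps^n=(\deg u)\,D_\eps^n\cdot Z_0^\eps,\qquad
P_\eps^{n-r}\cdot\Psi_\eta=D_\eps^{n-r}\cdot\Psi^\eps .
\]
By Proposition \ref{model}(ii), Lemma \ref{vol} applies on $Z_0^\eps$. It
gives $P_\eps^n\ge c\,P_\eps^{n-r}\cdot\Psi_\eta$, with $c$ independent of
$\eps$. By Proposition \ref{model}(iii), there is a fixed ample divisor $M$ on
$U$ such that every $M-P_\eps$ is pseudoeffective. Let $L$ be the pullback of
a very ample divisor on $H$. Lemma \ref{dom}, applied over
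$\overline{\C(T)}\cong\C$, gives a $\delta>0$ such that
$K_{V_\eta}+\eps A-\delta L$ is big on $U$ for all small $\eps$. Hence
\begin{equation}\label{psef}
K_{V_\eta}-\delta L\quad\text{is pseudoeffective on }U.
\end{equation}

Take a Galois closure of $\C(\cU)$ over $F$, with group $G$, and let $\Lambda$
be the compositum of the conjugates of $\C(\cH)$. It is finite over
$\Lambda^G=\Lambda\cap F$. Let $F'$ be the algebraic closure of $\Lambda^G$ in
$F$. If $F'=F$, then $\sum_{\gamma\in G}\gamma^*L$ is big on the generic fibre
of a $G$-equivariant model of the Galois closure. Averaging \eqref{psef} over
$G$, we find that $K_{V_\eta}$ is big, contrary to assumption. So $F'\ne F$.

It remains to see that $F'$ is vertical. Let $\chi$ be its map to
$\Chow(\cZ/T)$. Since $\C(\cH)$ is algebraic over $F'$, the map $h$ is
constant on each component of a general fibre of $\chi\circ u$. Therefore
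\[
\chi(u(x))\subset u\bigl(h^{-1}(h(x))\bigr)
\]
for general $x\in\cU$. This is a closed condition on the open set where
$\chi\circ u$ is defined, so it holds at a general point of the central fibre.
Thus for general $z\in Z_0$ the cycle $\chi(z)$ lies in a fibre of $b$, hence
in a fibre of $f$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\cX\to T$ be smooth and projective with connected fibres, and let
$f\colon X_0\rat Y$ be a dominant rational map to a variety of general type.
After replacing $T$ by an \'etale neighbourhood of $0$, there are a klt family
$\cZ$ and a fibre space $\cX\rat\cZ$ over $T$ such that

{\rm(i)} $Z_s$ is of general type for all $s\ne0$;

{\rm(ii)} $X_0$ dominates $Z_0$, and $f$ factors as $X_0\rat Z_0\rat Y$.
\end{theorem}

\begin{proof}
We may assume $\dim Y>0$. A variety generically finite over $Y$ is again of
general type, so we may pass to the Stein factorization whenever a fibre space
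is needed. The quotient $\C(\cX)$ is vertical, since its cycles are points. By
Lemma \ref{mrc} there is a non-uniruled quotient $F$ of $\cX$ with
$\C(Y)\subset F_0$. Choose one of least dimension, allowing \'etale base
changes, and let $\cZ$ be a klt family given by Proposition \ref{model}. If
$F$ were not of general type, then Proposition \ref{step} and Lemma \ref{mrc}
would produce another such quotient of smaller dimension. So $Z_\eta$ is of
general type, and (i) holds after shrinking $T$. Finally
$\C(Y)\subset F_0=\C(Z_0)\subset\C(X_0)$, which is (ii).
\end{proof}

\section{Applications}

All families in this section have connected fibres.

\begin{theorem}\label{lang}
Let $\cX\to S$ be a smooth projective morphism of varieties. Then $\ell(X_s)$
and $\elet(X_s)$ are lower semicontinuous for the Zariski topology on $S$. In
particular the set of $s$ for which $X_s$ is weakly special is Zariski closed.
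\end{theorem}

\begin{proof}
Let $\lambda$ be either function. It suffices to show that
$\lambda(X_s)\le\lambda(X_\eta)$ for all $s$, with equality on a dense open
set, because this can then be applied to every closed subvariety of $S$.

A dominant map to a variety of general type, from $X_\eta$ or from a finite
\'etale cover of it, spreads out over a variety dominating $S$. So
$\lambda(X_s)\ge\lambda(X_\eta)$ on a dense open set.

For the other inequality, recall that a very general fibre is isomorphic to
$X_\eta$ as an abstract scheme. Joining $s$ to a very general point by a curve
and normalizing, we may assume that $(S,s)=(T,0)$. Theorem \ref{main} then
gives $\ell(X_0)\le\ell(X_\eta)$. Every connected finite \'etale cover of
$X_0$ extends over an \'etale neighbourhood of $0$. Applying the same
inequality to the extensions, we get $\elet(X_0)\le\elet(X_\eta)$.
\end{proof}

For the core we use Campana's description by differential forms \cite{C}. Let
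$X$ be a compact K\"ahler manifold. A saturated rank one subsheaf
$L\subset\Omega^p_X$ satisfies $\kappa(L)\le p$, and it is called a
\emph{Bogomolov sheaf} if $\kappa(L)=p>0$. The number $\ess(X)$ is the largest
$p$ for which there is one, or $0$ if there is none. For each Bogomolov sheaf
$L$ there are a modification $X'\to X$ and a holomorphic fibre space
$f\colon X'\to Y$ onto a projective $p$-dimensional manifold, with the
following properties. Generically $L=f^*K_Y$. Divisors whose image in $Y$ has
codimension at least $2$ are exceptional over $X$. Finally, let $m_D$ be the
least multiplicity of a component of $f^*D$ dominating the prime divisor $D$.
Then $\Delta=\sum(1-1/m_D)D$ has simple normal crossing support, and
$K_Y+\Delta$ is big.

\begin{theorem}\label{core}
Let $\pi\colon\cX\to S$ be a smooth proper morphism of reduced complex spaces
with K\"ahler fibres. For each $q$, the set of $s$ with $\ess(X_s)\ge q$ is a
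closed analytic subset of $S$, and it is algebraic if $\pi$ is. In particular
every small deformation of a special K\"ahler manifold is special.
\end{theorem}

\begin{proof}
We first show that there is an $m$, depending only on $p$, such that every
Bogomolov sheaf $L\subset\Omega^p_X$ satisfies
\begin{equation}\label{growth}
h^0(X,L^{km})\ge\binom{k+p}{p}\qquad\text{for all }k\ge1 .
\end{equation}
The coefficients of $\Delta$ lie in a fixed set satisfying the descending
chain condition. So by Hacon, McKernan and Xu \cite[Theorem 1.3]{HMX}, there
is an $m=m(p)$ such that $|\lfloor m(K_Y+\Delta)\rfloor|$ defines a birational
map. Let $D'$ be a component of $f^*D$ dominating $D$, of multiplicity
$\mu\ge m_D$. The pullback of a section of this system, viewed as a section of
$(\Omega^p_{X'})^{\otimes m}$, has order at least
$m(\mu-1)-m\mu(1-1/m_D)\ge0$ along $D'$. It is thus holomorphic in codimension
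$1$ on $X$, so it is a section of $L^m$. We obtain $p+1$ sections of $L^m$
with algebraically independent ratios, and their monomials of degree $k$ give
\eqref{growth}.

Let $n$ be the dimension of the fibres. For a vector bundle $\cE$ on $\cX$, the
coherent sheaf $Q(\cE)=R^n\pi_*(\cE^*\otimes K_{\cX/S})$ commutes with base
change, and its fibre at $s$ is dual to $H^0(X_s,\cE)$. Take
$\cE=(\Omega^p_{\cX/S})^{\otimes m}$. Then $\mathbb P(Q(\cE))$ is proper over
$S$ and parametrizes pairs $(s,[\sigma])$ with $0\ne\sigma\in H^0(X_s,\cE)$.
The pairs for which $\sigma$ is at every point an $m$th tensor power form a
closed analytic subset $P$. Each such $\sigma$ determines a saturated rank one
subsheaf $L_\sigma\subset\Omega^p_{X_s}$, and $H^0(X_s,L_\sigma^{km})$ is the
kernel of
\[
H^0(X_s,\cE^{\otimes k})\to
H^0\bigl(X_s,\textstyle\bigwedge^2(\cE^{\otimes k})\bigr),
\qquad\tau\mapsto\tau\wedge\sigma^{\otimes k}.
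\]
Locally on $P$, this kernel is dual to the fibre of the cokernel of a map
between two sheaves of the form $Q(\,\cdot\,)$. Hence, for each $k$,
inequality \eqref{growth} for $L_\sigma$ defines a closed analytic subset of
$P$. The intersection $P'$ of all these subsets is closed analytic.

Every point of $P'$ gives a Bogomolov sheaf, and by \eqref{growth} every
Bogomolov sheaf in $\Omega^p_{X_s}$ arises in this way. So the set of $s$ for
which there is one is the image of $P'$, and it is closed analytic by the
proper mapping theorem. Now take the union over $p\ge q$. If $\pi$ is
algebraic, so are all these constructions.
\end{proof}

Since $\elet\le\ess$, the two theorems combine to give the following.

\begin{corollary}\label{both}
Let $\cX\to S$ be a smooth projective morphism of varieties, and let $0\in S$.

{\rm(i)} For $s$ in a dense open set,
$\elet(X_0)\le\elet(X_s)\le\ess(X_s)\le\ess(X_0)$.

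{\rm(ii)} If one fibre is special, then every fibre is weakly special.

{\rm(iii)} If $\elet(X_0)=\ess(X_0)$, then both functions are constant on a
Zariski neighbourhood of $0$.
\end{corollary}

When its base is of general type as a variety, the core itself deforms.

\begin{corollary}
Let $\cX\to T$ be smooth and projective, and suppose that the base $Y$ of the
core of $X_0$ is of general type. Then over an \'etale neighbourhood of $0$
there is a fibre space $\cX\rat\cZ$ onto a klt family, which restricts to the
core on every fibre.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the core of $X_0$. After shrinking $T$, the map
$X_s\rat Z_s$ is a fibre space for $s\ne0$, and Theorem \ref{core} gives
\[
\dim Y\le\dim Z_s\le\ess(X_s)\le\ess(X_0)=\dim Y .
\]
The core of $X_s$ dominates $Z_s$ and has the same dimension, so the two
agree. The map $Z_0\rat Y$ is generically finite. It is birational because
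$X_0\rat Y$ has irreducible general fibre.
\end{proof}

We can also remove the restriction to very general fibres from the basic
properties of the two maps. The \emph{Lang map} of $X$ is the maximal dominant
rational map from $X$ to a variety of general type. Its very general fibre has
$\ell=0$ \cite{A}, and the very general fibre of the core is special \cite{C}.
Theorems \ref{lang} and \ref{core} now give the following.

\begin{corollary}
Let $f\colon X\to Y$ be a morphism of projective manifolds. If $f$ represents
the Lang map, then every smooth fibre of $f$ has $\ell=0$. If $f$ represents
the core, then its fibres over a dense Zariski open set are special.
\end{corollary}

\begin{remark}
We do not claim that $\ell$, $\elet$ or $\ess$ is constant in general. Theorem
\ref{lang} also holds for smooth projective families over an analytic base,
since these are locally pulled back from a Hilbert scheme. We have not proved
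it for K\"ahler families.
\end{remark}

\end{document}
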